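\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}

\title{Near-optimal growth for products of translates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for any sets $A,D$ of $N\ge16$ complex numbers there is $d\in D$ with
\[
|(A+d)(A+d)|\ge N^2\exp\bigl(-C\sqrt{\log N\log\log N}\bigr).
\]
This proves a conjecture of Fang, He and Zhu, who obtained the exponent $5/3$.
It follows from a general theorem: some translate $A+d$ expands every set of
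polynomial size almost maximally under multiplication. We also obtain the optimal
exponent $k$ for $k$-fold products of a translate, and the optimal exponent $2$
for $A(A+A)$ and $A(A-A)$.
\end{abstract}

\maketitle

\section{Introduction}

For finite $A,B\subset\C$ we write $A+B$ and $AB$ for the sum set and the product
set, and $A^{(k)}$ for the $k$-fold product set. Given $A$ with $|A|=N$ and a set
$D$ of shifts, how large must $(A+d)(A+d)$ be for the best $d\in D$?

\subsection*{Previous results}
All results in this subsection concern real sets. With two independent shifts,
Roche-Newton \cite{RN} found $a,b\in A$ with $|(A+a)(A+b)|\gg N^2/\log N$. With one
shift, Fang, He and Zhu \cite{FHZ} proved that
\[
\max_{a\in A}|(A+a)(A+a)|\gg N^{5/3}.
\]
More generally, they defined $\beta(\alpha)$ as the largest exponent such that
$\max_{d\in D}|(A+d)(A+d)|\ge N^{\beta(\alpha)-o(1)}$ whenever $|D|\asymp N^\alpha$.
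Their main theorem is
\begin{equation}\label{old}
\beta(\alpha)\ge
\begin{cases}
\max(49/38,\,1+\alpha),&0<\alpha\le 1/2,\\
\min((4+\alpha)/3,\,2),&\alpha\ge1/2,
\end{cases}
\end{equation}
where $49/38$ comes from Stevens and Warren \cite{SW}. Adapting the constructions of
\cite{BSSZ,RSW}, they showed that $\beta(\alpha)<2$ for $0<\alpha<1$. They
conjectured that $\beta(1)=2$ \cite[Conjecture~1]{FHZ}.

For the related sets $A(A+a)$ (with the best $a\in A$), $A(A+A)$ and $A(A-A)$, the
best exponents we know of are $229/152$, $32/21$ and $7239/4733$, due to Bloom
\cite{Bloom}. All three are below $1.53$. Rudnev and Stevens \cite{RS} obtained
$127/80$ for $AA+AA$. The exponent $2$ was known for $A(A+A+A+A)$ \cite{MRS}.
Roche-Newton, Schildkraut and Warren \cite{RSW} showed that it fails for $AA+A$,
and singled out $A(A+A)$ as an open case.

\subsection*{New results}

\begin{thm}\label{main}
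There is an absolute constant $C$ with the following property. Let $A,D\subset\C$ be
finite, with $n=\min(|A|,|D|)\ge2$, and let $M\ge16$. For each $d\in D$ let
$U_d\subset\C\setminus\{0\}$ satisfy $1\le|U_d|\le M$. Then for some $d\in D$,
\[
|U_d(A+d)\setminus\{0\}|\ \ge\ n\,|U_d|\exp\bigl(-C\sqrt{\log n\,\log\log M}\bigr).
\]
\end{thm}

\begin{cor}\label{cor}
Let $A\subset\C$ with $|A|=N\ge16$, and put
$\Omega=\exp(C'\sqrt{\log N\log\log N})$ for a suitable absolute constant $C'$.
\begin{enumerate}
\item[(i)] For every finite nonempty $D\subset\C$,
\[
\max_{d\in D}|(A+d)(A+d)|\ge N\min(N,|D|)/\Omega .
\]
\item[(ii)] If $1\le T<N/\Omega$, then at most $T\Omega$ numbers $d\in\C$ satisfy
$|(A+d)(A+d)|\le TN$.
\item[(iii)] If $k\ge2$ and $|D|\ge N$, then
$\max_{d\in D}|(A+d)^{(k)}|\ge N^k/\Omega^{O_k(1)}$.
\item[(iv)] For either sign, $\max_{a\in A}|A(A\pm a)|\ge N^2/\Omega$. Hence
$A(A\pm A)$ and $AA\pm AA$ have at least $N^2/\Omega$ elements.
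\end{enumerate}
\end{cor}

Part (i) gives
\[
\beta(\alpha)\ge\min(1+\alpha,\,2).
\]
This proves the conjecture of \cite{FHZ} and improves \eqref{old} for all
$1/2<\alpha<2$. Together with the construction in \cite{FHZ}, it shows that
$\beta(\alpha)=2$ \emph{if and only if} $\alpha\ge1$. Part (ii) bounds the number of
$d$ with $|(A+d)(A+d)|\le N^{2-t}$ by $N^{1-t+o(1)}$ for each fixed $t\in(0,1]$. For
$t<1/2$ the bound in \cite{FHZ} is $O_t(N^{2-3t})$. The exponent in (iii), and the
exponent for $A(A\pm a)$, match the trivial upper bounds, and $A=\{1,\dots,N\}$ shows
that $2$ is optimal for $A(A\pm A)$ and $AA\pm AA$. We do not improve \eqref{old}
for $\alpha\le1/2$, and we prove no new bound for multiplicative energy.

\subsection*{Method}
We specialise to a number field, replace $d$ by $-d$, and use induction on $n$. If
all the sets $U_d(A-d)$ are small, the maps $(u,x)\mapsto u(x-d)$ have large fibres.
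At a place $v$, the size of the product is correlated with $|x-d|_v$, so the points
$x$ in a fibre are distributed differently from $A$. By the product formula, this
forces many pairs $(x,d)$ to lie in $v$-adic balls containing only a small
proportion of $A$. In such a ball the induction hypothesis gives many products that
are small at $v$. A product of controlled height cannot be small at too many
places, so there are many products in total.

Three ideas come from OpenAI's proof of the weak pinned distance theorem \cite{OAI}:
passing to a number field, comparing a large fibre with the whole set by the product
formula, and controlling small balls by smaller instances of the problem. That
theorem gives no rate, and concerns Euclidean distances from all but $o(|P|)$ pins of
a planar set $P$. Here there are only $N$ prescribed pins $(-d,-d)$ for the $N^2$
points of $A\times A$, and we use no result from \cite{OAI}. Smoothing point masses
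on small circles is borrowed from quantitative equidistribution theory \cite{FRL}.
Apart from textbook facts, the proof is self-contained.

\section{Preliminaries}

Logarithms are natural. Implied constants are absolute unless stated otherwise.
Averages $\E$ over finite sets are uniform. We fix $M\ge16$ and put $L=\log M$.

Let $K$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual
absolute value on $\Q_v$, and put $w_v=[K_v:\Q_v]/[K:\Q]$. Put $\epsilon_v=1$ if $v$
is archimedean and $\epsilon_v=0$ otherwise, so that $\sum_vw_v\epsilon_v=1$. At an
archimedean place we regard $K$ as a subfield of $\C$ through a corresponding
embedding. For $a\in K^*$, the product formula and the Weil height are
\[
\sum_vw_v\log|a|_v=0,\qquad
h(a)=\sum_vw_v\log^+|a|_v=\frac12\sum_vw_v\bigl|\log|a|_v\bigr|,
\]
and $h(0)=0$. The height does not depend on $K$, and
\[
h(1/a)=h(a),\qquad h(ab)\le h(a)+h(b),\qquad h(a\pm b)\le h(a)+h(b)+\log2 ;
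\]
see \cite[Chapter 1]{BG}. In particular $h(a/b)$ is a pseudometric on $\Qb^*$.

For finite $X\subset\Qb^*$ define
\[
\kappa(X)=\min\bigl\{|UX|/|U| : U\subset\Qb^*,\ 1\le|U|\le M\bigr\}.
\]
This is monotone in $X$, invariant under dilation, and at least $1$ if
$X\ne\emptyset$. Our first lemma is a standard ball-growing argument.

\begin{lem}\label{local}
Let $X\subset\Qb^*$ be finite and nonempty, with $h(x)\le T$ for all $x\in X$. There
is $U\subset\Qb^*$ with $1\le|U|\le M$, $|UX|\le e\,\kappa(X)|U|$, and
$h(u)\le2LT$ for all $u\in U$.
\end{lem}

\begin{proof}
Let $U_0$ attain $\kappa(X)$, and start with $R=U_0$. While $R\neq\emptyset$, pick a
centre $u_0\in R$ and put $R_i=\{u\in R:h(u/u_0)\le2iT\}$. Since
$1\le|R_i|\le e^L$, some integer $0\le i\le L$ has $|R_{i+1}|\le e|R_i|$. Call $R_i$
a cluster and delete $R_{i+1}$ from $R$.

The clusters have total size at least $|U_0|/e$. Elements $u,u'$ of different
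clusters satisfy $h(u/u')>2T$, so $uX\cap u'X=\emptyset$. Hence some cluster $U$ has
$|UX|\le e\,\kappa(X)|U|$. Divide it by its centre.
\end{proof}

The next lemma says that growth coming from different ranges of height adds up.

\begin{lem}\label{scales}
Let $X\subset\Qb^*$ be finite. Let $X_j\subset X$ be indexed by finitely many
integers $j$, with $2^{j-1}\le h(x)\le2^{j+2}$ for $x\in X_j$. Then
$\sum_j\kappa(X_j)\ll L\,\kappa(X)$.
\end{lem}

\begin{proof}
Let $U$ attain $\kappa(X)$. For $y\in\Qb^*$ put $U(y,j)=\{u\in U:h(u/y)\le2^j\}$. Say
that $y$ \emph{doubles at $j$} if $U(y,j+3)\ne\emptyset$ and
$|U(y,j+3)|\ge2|U(y,j-3)|$. Treating each residue class modulo $6$ separately, we
see that a given $y$ doubles at no more than $J=6(1+\log_2M)$ integers. Let $U_j$ be
the set of $u\in U$ that do not double at $j$. Then $|U_j|\ge|U|/2$ for all but at
most $2J$ indices $j$.

Let $m=ux$ with $u\in U_j$ and $x\in X_j$. The bounds on $h(x)$ show that $U(u,j-3)$
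and $U(m,j-3)$ are disjoint, and that both lie in $U(u,j+3)\cap U(m,j+3)$. As $u$
does not double at $j$, we get $|U(m,j-3)|<|U(u,j-3)|$. Therefore $m$ doubles at
$j$.

It follows that $\sum_j|U_jX_j|\le J|UX|$. So the indices with $|U_j|\ge|U|/2$
contribute at most $2J\kappa(X)$ to $\sum_j\kappa(X_j)$. Each of the other indices
contributes at most $\kappa(X)$.
\end{proof}

For disjoint finite nonempty $A,D\subset\Qb$ define
\[
W(A,D)=\E_{x,x'\in A}\,\E_{d\in D}\ h\Bigl(\frac{x-d}{x'-d}\Bigr).
\]
We need a lower bound in the spirit of the Zhang--Zagier inequality \cite{Zag}.

\begin{lem}\label{five}
If $|A|\ge3$ and $|D|\ge2$, then $W(A,D)\gg1$.
\end{lem}

\begin{proof}
By averaging, it suffices to show that for distinct $x_1,x_2,x_3,d_1,d_2\in\Qb$, one
of the ratios $t_{ijl}=(x_i-d_l)/(x_j-d_l)$ has height $\gg1$. Suppose they all have
height at most $\varepsilon\in(0,1]$. Apply an affine map so that $x_1=0$ and
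$x_2=1$. Then $d_l=1/(1-t_{21l})$ and $x_3=d_1(1-t_{311})$, so all differences
$\Delta$ of two of the five points have height $O(1)$. Averaging over the
archimedean places, we find one at which
\[
\sum_\Delta\bigl|\log|\Delta|_v\bigr|
+\varepsilon^{-1}\sum_{i,j,l}\bigl|\log|t_{ijl}|_v\bigr|=O(1).
\]
If this were possible for arbitrarily small $\varepsilon$, compactness would give
five distinct complex numbers with $|x_1-d_l|=|x_2-d_l|=|x_3-d_l|$ for $l=1,2$. But
two circles with different centres have at most two common points.
\end{proof}

The last lemma is a form of the classical positivity of logarithmic energy.

\begin{lem}\label{radial}
Let $\sigma$ be a finite real linear combination of uniform measures on circles of
positive radius in $\C$, with total mass zero. For every $d\in\C$,
\[
-\iint\log|y-z|\,d\sigma(y)\,d\sigma(z)\ \ge\
\int_\R\sigma\bigl(\{y:\log|y-d|\le t\}\bigr)^2\,dt .
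\]
\end{lem}

\begin{proof}
Write $y-d=e^{a+i\phi}$, $z-d=e^{b+i\psi}$ and $\zeta=e^{-|a-b|+i(\phi-\psi)}$. Then
\[
-\log|y-z|=-\tfrac12(a+b)-\tfrac12|a-b|-\log|1-\zeta|,
\]
and each term is integrable against $|\sigma|\otimes|\sigma|$. Integrate against
$\sigma\otimes\sigma$. The first term gives zero. The second gives the right side of
the lemma, because $|a-b|=\int(\one_{a\le t}-\one_{b\le t})^2dt$. For $0<r<1$,
\[
-\log|1-r\zeta|=\sum_{j\ge1}\frac{r^j}{j}\,e^{-j|a-b|}\cos j(\phi-\psi)
\]
is a uniformly convergent sum of positive semidefinite kernels, so its integral is
nonnegative. Since $|1-\zeta|/2\le|1-r\zeta|\le2$, we may let $r\to1$ by dominated
convergence.
\end{proof}

\section{The inductive step}

For real $y>0$, let $Q(y)$ be the least $Q\ge1$ such that
\[
\max_{d\in D}\kappa(A-d)\ge|A|/Q
\]
for all disjoint $A,D\subset\Qb$ with $1\le|A|=|D|\le y$. The function $Q$ is
nondecreasing, and $Q(y)\le\max(1,y)$.

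\begin{prop}\label{step}
For every $\gamma\in(0,1]$ there is $c>0$ with the following property. Let
$A,D\subset\Qb$ be finite and disjoint, with $1\le N=|A|\le|D|$. Suppose that
$H\ge1$ and
\[
\max_{x\in A}h(x)\le H,\qquad \E_{d\in D}h(d)\le H,\qquad W(A,D)\ge\gamma H.
\]
Then for $0<\theta\le cL^{-4}$,
\[
\Phi:=\E_{d\in D}\Bigl[\Bigl(1+\frac{h(d)}H\Bigr)\frac{\kappa(A-d)}N\Bigr]
\ \ge\ cL^{-3}\min\Bigl(\theta,\frac1{Q(\theta N)}\Bigr).
\]
\end{prop}

\begin{proof}
Implied constants in this proof may depend on $\gamma$ but not on $c$, and
$c\le1/4$ is taken sufficiently small. We may assume that $\Phi<c\theta L^{-2}$.
Since $\Phi\ge1/N$, this gives $\theta N\ge2$. Our error terms will be bounded in
terms of
\begin{equation}\label{err}
\mathcal E:=\sqrt\theta+H\Phi/\theta\ \le\ 2\sqrt c\,HL^{-2}.
\end{equation}

Put $H_y=H+h(y)$, so that $\E_dH_d\le2H$, and $h(x-d)\le2H_d$ for $x\in A$. For each
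$d\in D$, apply Lemma~\ref{local} to $A-d$ to obtain a set $U_d$, and put
$P_d=U_d(A-d)$. Then
\begin{equation}\label{U}
h(u)\le4LH_d\ \ (u\in U_d),\qquad h(m)\le6LH_d\ \ (m\in P_d),\qquad
\E_d\frac{H_d|P_d|}{N|U_d|}\le eH\Phi .
\end{equation}
Fix a number field $K$ containing $A$, $D$ and all the $U_d$. Every sum over its
places below has only finitely many nonzero terms.

Let $\mu$ and $\nu$ be the uniform probability measures on $A$ and $D$. Choose
$d\in D$ uniformly. Given $d$, choose $x\in A$ and $u\in U_d$ uniformly and
independently, and put $m=u(x-d)$. The law $\lambda$ of $x$ given $(d,m)$ is uniform
on the fibre $F=\{y\in A:m/(y-d)\in U_d\}$. We have
\begin{equation}\label{fibre}
\E[\lambda\mid d]=\mu,\qquad \E\frac1{|F|}=\E_d\frac{|P_d|}{N|U_d|}\le e\Phi .
\end{equation}

\medskip\noindent\textbf{Step 1. A smoothed logarithmic kernel.}
For $y\in A\cup D$, let $\rho_v(y)$ be the largest $r\in(0,1]$ such that
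\[
\#\{z\in A:|z-y|_v<r\}\le\theta N .
\]
Then $|\rho_v(y)-\rho_v(z)|\le|y-z|_v$. At a nonarchimedean place,
$|y-z|_v<\rho_v(y)$ implies $\rho_v(z)=\rho_v(y)$. If $\rho_v(y)<1$, at least
$\theta N/2$ points $z\in A\setminus\{y\}$ satisfy $|z-y|_v\le\rho_v(y)$. Hence
\begin{equation}\label{rho}
\sum_vw_v\log\frac1{\rho_v(y)}\le\frac2{\theta N}\sum_{z\in A\setminus\{y\}}h(z-y)
\ll\frac{H_y}\theta .
\end{equation}
For $y\ne z$ put $s_v(y,z)=\log^+(\rho_v(y)/|y-z|_v)$, and define
\[
S=\sum_vw_v\,\E_{d\in D}\E_{x\in A}\,s_v(d,x),\qquad
S'=\sum_vw_v\frac1{N^2}\sum_{\substack{x,x'\in A\\x\ne x'}}s_v(x,x').
\]
These measure the pairs lying in balls that contain at most $\theta N$ points of $A$.

We define a symmetric kernel $G_v$ on $A\cup D$, and a smoothed version
$\ell_v(y,d)$ of $\log|y-d|_v$. At a nonarchimedean place put
\[
G_v(y,z)=\log\max\bigl(|y-z|_v,\rho_v(y),\rho_v(z)\bigr),\qquad
\ell_v(y,d)=G_v(y,d).
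\]
At an archimedean place let $\omega,\omega'$ be independent uniform points of the
unit circle, and put
\[
G_v(y,z)=\E_{\omega,\omega'}\log\bigl|y+\theta\rho_v(y)\omega-z-\theta\rho_v(z)\omega'\bigr|,
\qquad \ell_v(y,d)=\log|y+\theta\rho_v(y)\omega-d| .
\]
Extend $G_v$ bilinearly to signed measures. We claim that for distinct
$y,z\in A\cup D$, for $x\in A$ and $d\in D$, and for every signed measure $\sigma$ on
$A\cup D$ of mass zero,
\begin{gather}
G_v(y,z)\ge\log|y-z|_v,\qquad G_v(y,y)=\log\rho_v(y)+\epsilon_v\log\theta,\label{G1}\\
\bigl|G_v(y,z)-\log|y-z|_v-s_v(y,z)\bigr|
\le\epsilon_v\log(1/\theta)\,\one_{|y-z|_v<\rho_v(y)},\label{G2}\\
\E_\omega\bigl|\ell_v(x,d)-\log|x-d|_v\bigr|
\le s_v(d,x)+\epsilon_v\bigl(4\theta+2\cdot\one_{|x-d|_v<\rho_v(d)}\bigr),\label{G3}\\
-G_v(\sigma,\sigma)\ge
\int_\R\Bigl(\sum_y\sigma(y)\,\PP_\omega(\ell_v(y,d)\le t)\Bigr)^2dt\ \ge0.\label{G4}
\end{gather}

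Suppose that $v$ is nonarchimedean. Then $G_v(y,z)=\log\max(|y-z|_v,\rho_v(y))$,
which gives \eqref{G1}--\eqref{G3}. The relation $G_v(y,z)\le t$ is an equivalence
relation on $\{y:\log\rho_v(y)\le t\}$. Since $\sigma$ has mass zero,
\[
-G_v(\sigma,\sigma)=\int_\R\sum_{y,z}\sigma(y)\sigma(z)\one_{G_v(y,z)\le t}\,dt
=\int_\R\sum_{\text{classes }Y}\sigma(Y)^2\,dt .
\]
The set $\{y:\ell_v(y,d)\le t\}$ is empty or is a class, so \eqref{G4} follows.

Suppose that $v$ is archimedean. The identity
$\E_\omega\log|a+r\omega|=\log\max(|a|,r)$ gives \eqref{G1}, and also
$G_v(y,z)\ge\log(\theta\rho_v(y))$. If $|y-z|\ge\rho_v(y)$, then
$\rho_v(z)\le2|y-z|$, the two circles bound disjoint discs, and
$G_v(y,z)=\log|y-z|$. Otherwise $\rho_v(z)\le2\rho_v(y)$, and so
$G_v(y,z)\le\log(2\rho_v(y))$. This proves \eqref{G2}. The left side of \eqref{G3}
equals $\E_\omega|\log|1+a\omega||$ with $a=\theta\rho_v(x)/|x-d|$. If
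$|x-d|\ge\rho_v(d)$, then $a\le2\theta\le1/2$, and this is at most $4\theta$.
Otherwise $a\le\rho_v(d)/|x-d|$, and it is at most
$2\log(1+a)-\log^+a\le\log^+a+2$. Finally, \eqref{G4} is Lemma~\ref{radial}.

\medskip\noindent\textbf{Step 2. The product formula.}
We measure the difference between a fibre and the whole set by
\[
\Delta_v(t)=(\lambda-\mu)\bigl(\{y\in A:\log|y-d|_v\le t\}\bigr),\qquad
V=\sum_vw_v\,\E\int_\R\Delta_v(t)^2\,dt .
\]
Here $\Delta_v(t)$ is a function of $(d,m)$. We show that
\begin{equation}\label{upper}
S'\ll S+\mathcal E,\qquad V\ll S+\mathcal E .
\end{equation}

Put $G=\sum_vw_vG_v$. The product formula, \eqref{G1} and \eqref{rho} give
\begin{equation}\label{sign}
G(y,z)\ge0\quad(y\ne z),\qquad 0\le -G(y,y)\ll H_y/\theta .
\end{equation}
Using $1/|D|\le1/N\le\Phi$ and \eqref{fibre}, we deduce that
\[
-G(\nu,\nu)\le O(\mathcal E),\qquad -\E\,G(\lambda,\lambda)\le O(\mathcal E).
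\]
The indicator in \eqref{G2} has average at most $\theta$ over $z\in A$, and
$\theta\log(1/\theta)\le\sqrt\theta$. So \eqref{G2} and the product formula, with
\eqref{sign} for the diagonal terms, give
\[
G(\mu,\nu)=S+O(\mathcal E),\qquad G(\mu,\mu)=S'+O(\mathcal E).
\]
By \eqref{G4} with $\sigma=\mu-\nu$,
\[
G(\mu,\mu)\le2G(\mu,\nu)-G(\nu,\nu)\le2S+O(\mathcal E).
\]
This proves the first bound in \eqref{upper}. As $\E\lambda=\mu$, it also gives
\begin{equation}\label{energy}
-\E\,G(\lambda-\mu,\lambda-\mu)=G(\mu,\mu)-\E\,G(\lambda,\lambda)\le2S+O(\mathcal E).
\end{equation}

It remains to remove the smoothing. For fixed $v$ and $d$ put
\[
f_t(y)=\one_{\log|y-d|_v\le t}-\PP_\omega(\ell_v(y,d)\le t).
\]
Given $d$, the variable $\lambda(f_t)=\E[f_t(x)\mid d,m]$ has mean $\mu(f_t)$ and
variance at most $\mu(f_t^2)\le\mu(|f_t|)$. Moreover $\int_\R|f_t(x)|\,dt$ is at most
the left side of \eqref{G3}. Hence
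\[
\sum_vw_v\,\E\int_\R\bigl((\lambda-\mu)(f_t)\bigr)^2dt\le S+6\theta .
\]
Now apply \eqref{G4} with $\sigma=\lambda-\mu$, and use \eqref{energy} and
$(a+b)^2\le2a^2+2b^2$. This gives $V\le 6S+O(\mathcal E)$.

\medskip\noindent\textbf{Step 3. Fibres differ from the whole set.}
We show that
\begin{equation}\label{lower}
V\gg HL^{-2}.
\end{equation}
Fix $v$ and condition on $d$. Let $b$ be a median of $\log|x-d|_v$, and put
\[
\xi=\log|x-d|_v-b,\qquad \eta=\log|u|_v .
\]
These variables are independent, and $\xi+\eta=\log|m|_v-b$ is determined by $m$. Let
$\xi'$ be a further independent copy of $\xi$. Put $R=32L/\gamma$, and for $t>0$ let
\[
g_t(y)=\max\bigl(-R-1,\min(R+1,y/t)\bigr),\qquad
\phi_t=\one_{\xi>t}+\one_{\xi>-t}.
\]
For every real $a$,
\[
\Cov\bigl(\one_{\xi>a},g_t(\xi+\eta)\bigr)
=\E\bigl[\one_{\xi>a\ge\xi'}\bigl(g_t(\xi+\eta)-g_t(\xi'+\eta)\bigr)\bigr],
\]
and the integrand is nonnegative. For $a=t$ it is at least $1$ when $\xi>t$,
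$\xi'\le0$ and $|\eta|\le Rt$. For $a=-t$ it is at least $1$ when $\xi\ge0$,
$\xi'\le-t$ and $|\eta|\le Rt$. Since $0$ is a median of $\xi$,
\[
\Cov(\phi_t,g_t(\xi+\eta))\ge\tfrac12\PP(|\xi|>t)\,\PP(|\eta|\le Rt)
\ge\tfrac12\bigl(\PP(|\xi|>t)-\PP(|\eta|>Rt)\bigr).
\]
On the other hand, conditioning on $m$ gives
\[
\Cov(\phi_t,g_t(\xi+\eta))
=-\E\bigl[(\Delta_v(b+t)+\Delta_v(b-t))\,g_t(\xi+\eta)\bigr].
\]
Integrate over $t>0$, average over $d$, and sum over $v$ with weights $w_v$. As
$\int_0^\infty g_t(y)^2dt=2(R+1)|y|$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{CS}
\frac12\sum_vw_v\Bigl(\E|\xi|-\frac{\E|\eta|}R\Bigr)
\le(2V)^{1/2}\Bigl(2(R+1)\sum_vw_v\E|\xi+\eta|\Bigr)^{1/2},
\end{equation}
where the expectations now include $d$. A median minimises the mean absolute
deviation, so
\[
\gamma H\le W(A,D)=\frac12\sum_vw_v\E|\xi-\xi'|\le\sum_vw_v\E|\xi|
\le2\,\E h(x-d)\le8H .
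\]
Also $\sum_vw_v\E|\eta|=2\,\E h(u)\le16LH$ by \eqref{U}. So the left side of
\eqref{CS} is at least $\gamma H/4$, and the right side is $O(L\sqrt{VH})$. This
proves \eqref{lower}.

For small $c$, the bounds \eqref{err}, \eqref{upper} and \eqref{lower} imply
\begin{equation}\label{S}
S\gg HL^{-2},\qquad S'\ll S .
\end{equation}

\medskip\noindent\textbf{Step 4. Induction in small balls.}
Put $\tau_v=4^{\epsilon_v}$. For each $v$ and $r>0$, partition $A$ into
\emph{pieces}. At a nonarchimedean place use the closed balls of radius $r$. At an
archimedean place use the standard grid of half-open squares of side $r/2$. Each
piece has diameter at most $r$, and a closed ball of radius $r$ meets at most $25$
pieces.

Consider the triples $(v,d,r)$ with $d\in D$ and $0<r<\rho_v(d)/\tau_v$. For each,
let $B=B(v,d,r)$ be a largest piece meeting the closed ball of radius $r$ about $d$.
Break ties by a fixed ordering of the subsets of $A$, and put $B=\emptyset$ if there
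is no such piece. Every $y\in B$ has $|y-d|_v\le2^{\epsilon_v}r$. By the properties
of $\rho_v$ in Step~1,
\begin{equation}\label{piece}
|y-d|_v\le\tau_vr<\rho_v(d)\ \text{ and }\ \rho_v(y)>r\quad(y\in B),
\qquad |B|\le\theta N .
\end{equation}
We have
\[
S=\sum_vw_v\E_d\int_0^{\rho_v(d)}\mu(\{y:|y-d|_v\le r\})\,\frac{dr}r,
\]
and the ranges $r\ge\rho_v(d)/\tau_v$ contribute at most $\theta\log4\le S/2$. Hence
\begin{equation}\label{mass}
\sum_vw_v\E_d\int_0^{\rho_v(d)/\tau_v}\frac{|B(v,d,r)|}N\,\frac{dr}r\ge\frac S{50}.
\end{equation}

Write $Q=Q(\theta N)$ and $\Lambda=\max(1,200S'/S)$. By \eqref{S}, $\Lambda\ll1$.
Call a triple \emph{bad} if $\kappa(B-d)<|B|/(\Lambda Q)$, and \emph{good}
otherwise. A bad triple has $|B|\ge2$.

Fix $v$, $r$ and a piece $B$. Fewer than $|B|/\Lambda$ elements $d$ give a bad triple
with this piece. Otherwise we could take $s=\lceil|B|/\Lambda\rceil\le\theta N$ such
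elements and $s$ elements of $B$, and the definition of $Q$ would give
$\kappa(B-d)\ge s/Q$ for one of these $d$. Using $|D|\ge N$,
$|B|^2\le2|B|(|B|-1)$ and \eqref{piece}, we get for fixed $v$ and $r$
\[
\E_d\Bigl[\one_{\rm bad}\frac{|B(v,d,r)|}N\Bigr]\le\frac2{\Lambda N^2}\,
\#\{(y,z)\in A^2:y\ne z,\ |y-z|_v\le r<\rho_v(y)\}.
\]
Integrating against $dr/r$ and summing over $v$, we see that bad triples contribute
at most $2S'/\Lambda\le S/100$ to \eqref{mass}. So good triples contribute at least
$S/100$.

\medskip\noindent\textbf{Step 5. Counting products.}
Take a good triple and put $t=\tau_vr\in(0,1)$. Let
$U'=\{u\in U_d:|u|_v\le t^{-1/2}\}$. By \eqref{piece}, every $m\in U'(B-d)$ has
$|m|_v\le t^{1/2}$. By goodness there are at least $|U'||B|/(\Lambda Q)$ such $m$.
As $|B|/N\le\theta$,
\[
\frac{|B|}N\le\Lambda Q\,\frac{\#\{m\in P_d:|m|_v\le t^{1/2}\}}{N|U_d|}
+\theta\,\frac{\#\{u\in U_d:|u|_v>t^{-1/2}\}}{|U_d|}.
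\]
Integrate this over the good triples as in \eqref{mass}. On the right, extend the
integration to all $t\in(0,1)$, and use
\[
\sum_vw_v\int_0^1\one_{|m|_v\le t^{1/2}}\frac{dt}t=2h(m),\qquad
\sum_vw_v\int_0^1\one_{|u|_v>t^{-1/2}}\frac{dt}t=2h(u).
\]
With \eqref{U} we obtain
\[
\frac S{100}\le2\Lambda Q\,\E_d\frac{\sum_{m\in P_d}h(m)}{N|U_d|}+2\theta\,\E h(u)
\ll QLH\Phi+\theta LH .
\]
Since $S\gg HL^{-2}$ and $\theta\le cL^{-4}$, the last term can be absorbed when $c$
is small. Thus $\Phi\gg L^{-3}/Q$, which proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}

We now remove the hypotheses on heights.

\begin{prop}\label{rec}
There is an absolute constant $C_0\ge1$ such that for all $y>0$ and
$0<\theta\le(C_0L^4)^{-1}$,
\[
Q(y)\le C_0L^4\max\bigl(1/\theta,\,Q(\theta y)\bigr).
\]
\end{prop}

\begin{proof}
Let $A,D\subset\Qb$ be disjoint with $1\le|A|=|D|=n\le y$. Put
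$\kappa^*=\max_{d\in D}\kappa(A-d)$ and $\delta=\min(\theta,1/Q(\theta y))$. We must
show that $\kappa^*\gg L^{-4}\delta n$, and may assume $n\ge6$. We will apply
Proposition~\ref{step} only with absolute constants $\gamma$, so its condition on
$\theta$ holds if $C_0$ is large.

Applying the same invertible affine map over $\Qb$ to $A$ and $D$ does not change
$\kappa^*$. So we may assume that $\E_{d\in D}h(d)$ is within $1$ of its infimum over
all such maps. Put $H_0=1+\E_{d\in D}h(d)$.

Fix distinct $x,x'\in A$ and write
\[
t_d=\frac{x-d}{x'-d},\qquad z_d=\frac1{t_d-1}=\frac{x'-d}{x-x'}.
\]
The map $d\mapsto z_d$ is affine and invertible, and $h(z_d)\le h(t_d)+\log2$. Our
normalisation therefore gives
\begin{equation}\label{n1}
\E_{d\in D}h(t_d)\ge H_0-3 .
\end{equation}
For distinct $d,d'\in D$ we have $x'=d+(d'-d)/(1-z_{d'}/z_d)$, and so
\begin{equation}\label{n2}
h(x')\le h(t_d)+h(t_{d'})+2h(d)+h(d')+4 .
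\end{equation}
Let $A'=\{x\in A:h(x)\le100H_0\}$.

\smallskip\noindent\emph{Case 1: $|A'|\ge n/2$.}
By \eqref{n1}, $W(A',D)\ge\frac23(H_0-3)$. By Lemma~\ref{five}, $W(A',D)\gg1$.
Hence $W(A',D)\gg H_0$. Proposition~\ref{step}, applied to $A'$ and $D$ with
$H=100H_0$, gives $2\kappa^*/|A'|\ge\Phi\gg L^{-3}\delta$.

\smallskip\noindent\emph{Case 2: $|A'|<n/2$.}
By Markov's inequality, $D'=\{d\in D:h(d)\le2H_0\}$ has at least $\lceil n/2\rceil$
elements. Take $\lceil n/2\rceil$ elements of $A\setminus A'$, and partition them
into nonempty classes $A_j$ according to $2^j\le h(x)<2^{j+1}$. Every index that
occurs has $2^j>50H_0$.

For distinct $x,x'\in A_j$ and distinct $d,d'\in D'$, \eqref{n2} gives
\[
h(t_d)+h(t_{d'})\ge2^j-10H_0\ge2^{j-1}.
\]
So $W(A_j,D')\ge2^{j-3}$ if $|A_j|\ge2$. Proposition~\ref{step} with $H=2^{j+1}$, for
which $1+h(d)/H\le2$ on $D'$, now gives
\[
\E_{d\in D'}\kappa(A_j-d)\gg L^{-3}\delta|A_j| .
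\]
This also holds trivially if $|A_j|=1$. For $x\in A_j$ and $d\in D'$ we have
$|h(x-d)-h(x)|\le3H_0$, so $2^{j-1}\le h(x-d)\le2^{j+2}$. By Lemma~\ref{scales},
\[
L\kappa^*\gg\sum_j\E_{d\in D'}\kappa(A_j-d)\gg L^{-3}\delta n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $b=\log(C_0L^4)$, so that $b\ll\log\log M$. We claim that
\begin{equation}\label{Q}
Q(n)\le\exp\bigl(3\sqrt{b\log n}\bigr).
\end{equation}
If $\log n\le b$, this follows from $Q(n)\le n$. Otherwise take
$\theta=\exp(-\sqrt{b\log n})\le e^{-b}$ and $J=\lceil\sqrt{(\log n)/b}\,\rceil$.
Then $\theta^Jn\le1$, so $Q(\theta^Jn)=1$. Applying Proposition~\ref{rec} $J$ times
gives $Q(n)\le e^{bJ}/\theta$, which implies \eqref{Q}.

Now let $A$, $D$ and $U_d$ be as in the theorem. Choose $A_1\subset A$ and
$D_1\subset D$, each of size $\lfloor n/2\rfloor$, with $A_1\cap(-D_1)=\emptyset$.
Put
\[
Z=\{0\}\cup A_1\cup(-D_1)\cup\bigcup_{d\in D_1}U_d .
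\]
Let $\mathcal R\subset\C$ be the $\Q$-algebra generated by $Z$ and the inverses of
the nonzero elements of $Z-Z$. It is finitely generated, so the Nullstellensatz gives
a $\Q$-algebra homomorphism $\varphi:\mathcal R\to\Qb$. This map sends units to
units, so it is injective on $Z$. In particular $\varphi(A_1)$ and $\varphi(-D_1)$
are disjoint sets of size $\lfloor n/2\rfloor$, and $\varphi(U_d)\subset\Qb^*$ has
size $|U_d|$. By the definition of $Q$, some $d\in D_1$ satisfies
\[
|U_d(A_1+d)|\ge\bigl|\varphi(U_d)\bigl(\varphi(A_1)+\varphi(d)\bigr)\bigr|
\ge|U_d|\,\frac{\lfloor n/2\rfloor}{Q(n)} .
\]
All elements of $U_d(A_1+d)$ are nonzero. The theorem follows from \eqref{Q}, since
$\lfloor n/2\rfloor\ge n/3$ and the factor $3$ can be absorbed into $C$.
\end{proof}

\section{Proof of Corollary \ref{cor}}

Let $k\ge2$ and $n=\min(N,|D|)$. Part (i) is trivial when $n=1$, so assume $n\ge2$.
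For $d\in D$ put $X_d=(A+d)\setminus\{0\}$. Choose $j\in\{1,\dots,k-1\}$, depending
on $d$, to minimise $|X_d^{(j+1)}|/|X_d^{(j)}|$, and put $U_d=X_d^{(j)}$. Apply
Theorem~\ref{main} with $M=N^k$. For the resulting $d$, each of these $k-1$ ratios is
at least $n\exp(-C\sqrt{\log N\log\log M})$. Therefore
\[
|(A+d)^{(k)}|\ge(N-1)\,n^{k-1}\exp\Bigl(-C(k-1)\sqrt{\log N\,\log(k\log N)}\Bigr).
\]
This proves (i) and (iii).

If (ii) failed, there would be a set $D$ of $\lfloor T\Omega\rfloor+1\le N$ numbers
$d$ with $|(A+d)(A+d)|\le TN$. This contradicts (i).

For (iv), apply Theorem~\ref{main} with $D=\pm A$, $U_d=A\setminus\{0\}$ and $M=N$,
and note that $A(A\pm a)\subset A(A\pm A)\subset AA\pm AA$. \qed

\end{document}
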